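# Isogeny bounds independent of the field of definition, and a conjecture of Mocz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two isogenous abelian varieties over $\overline{\mathbb Q}$ are linked by an isogeny whose degree is bounded in terms of their dimension and Faltings heights alone. This proves Mocz's conjecture that the Faltings height has the Northcott property on each isogeny class. We also obtain the Northcott property for CM abelian varieties of fixed dimension, and the unramified Fontaine–Mazur conjecture for subfields of $K(A[p^\infty])$. All results are unconditional.

## 1. Introduction

Fix $\overline{\mathbb Q}\subset\mathbb C$, and let $h_F$ be the stable Faltings height. Let $\mathcal A(g,c)$ be the set of isomorphism classes of $g$-dimensional abelian varieties over $\overline{\mathbb Q}$ with $h_F\le c$. The degree of the field of definition is unrestricted, so this set is infinite for large $c$.

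**Conjecture (Mocz).** Every isogeny class meets $\mathcal A(g,c)$ in a finite set.

### Previous results

The following are the best results I know. Attributions and references are from memory.

* Faltings [Fa] proved finiteness over a fixed number field. Masser–Wüstholz [MW] and Gaudron–Rémond [GR] bound minimal isogeny degrees and discriminants of endomorphism rings. Their bounds depend on the height **and on the degree of a field of definition**.
* For non-CM elliptic curves, the conjecture follows from Szpiro–Ullmo [SU].
* Mocz [Mo] studied CM isogeny classes. She proved that $\mathcal A(g,c)$ has finitely many CM members, **assuming the Colmez and Artin conjectures**.
* Kisin and Mocz [KM] proved the conjecture for the isogeny class of $A$, **assuming the Mumford–Tate conjecture for $A$**.

### New results

The *type* of $A$ is the isomorphism class of the pair consisting of the lattice $H_1(A(\mathbb C),\mathbb Z)$ and the ring $\operatorname{End}A$ acting on it.

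**Theorem 1.** Let $g\ge1$ and $c\in\mathbb R$.

1. The members of $\mathcal A(g,c)$ have finitely many types. In particular, they have finitely many endomorphism rings.
2. There is a number $\kappa(g,c)$ such that any two isogenous members of $\mathcal A(g,c)$ are linked by an isogeny of degree at most $\kappa(g,c)$.

**Corollary 2.** Mocz's conjecture holds. Moreover, $\mathcal A(g,c)$ has only finitely many CM members.

Theorem 1 is stronger than the conjecture because it is uniform in the isogeny class. The proof does not make $\kappa$ effective.

**Corollary 3.** Let $A$ be an abelian variety over a number field $K$, and let $p$ be a prime. Every subextension of $K(A[p^\infty])/K$ that is unramified at all places above $p$ is finite.

This is the unramified Fontaine–Mazur conjecture [FM] for these fields. I know of no earlier proof for arbitrary $A$.

All of these follow from a statement about families. Call $s$ a *jumping point* of an abelian scheme $\mathcal B\to S$ if some endomorphism of the fibre $B_s$ is not a specialization of an endomorphism of the geometric generic fibre.

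**Theorem 4.** Let $S$ be a smooth connected variety over $\overline{\mathbb Q}$. Let $\mathcal B\to S$ be a principally polarized abelian scheme of relative dimension $g$ with quasi-finite moduli map. For every $c$, the jumping points $s\in S(\overline{\mathbb Q})$ with $h_F(B_s)\le c$ are not Zariski dense.

### Method and credit

Pazuki [Pa] controls the Weil heights of modular invariants of isogenous curves by passing through the Faltings height. He then interpolates, turning bounds for points into a bound for the whole modular correspondence.

We use a similar comparison of heights for the correspondences
$$B\longmapsto B^2/\operatorname{graph}(\theta),\qquad \theta\in\operatorname{End}(B[\ell^k]),$$
with Zhang's inequality playing a role analogous to Lagrange interpolation. If $\theta$ comes from an endomorphism of $B$, the quotient is isomorphic to $B^2$. A dense set of jumping points of bounded height therefore bounds the normalized heights of a tower of such correspondences, independently of $k$. We contradict this bound in a single fibre.

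The graph construction is due to Tate and Zarhin. The link between height growth and Hodge–Tate theory comes from [Fa], [Far] and [KM]. Habegger [Ha] used heights of modular curves to prove unboundedness of heights on certain isogeny loci.

## 2. Quoted results

Let $h\ge0$ be the absolute logarithmic Weil height on projective space, with Euclidean norms at the infinite places.

For a prime $\ell$, let $\mathcal O$ be the valuation ring of $\mathbb C_\ell$, with $v(\ell)=1$. The *length* of a torsion module $\bigoplus\mathcal O/a_i$ is $\sum v(a_i)$. For a group scheme $G$, let $\omega_G$ be its cotangent module along the identity. When this is a torsion $\mathcal O$-module, let $d(G)$ be its length.

The letter $\sigma$ denotes an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$. We write $\mathbb E_\sigma$ for the average of a quantity that depends only on the restriction of $\sigma$ to some number field.

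**(A) Faltings heights** [Fa, Ra, Za]. The height $h_F$ is additive on products, invariant under duality, and bounded below in each dimension. The variety $(A\times A^\vee)^4$ admits a principal polarization. For an isogeny $\varphi:A\to A'$ of $\ell$-power degree,
$$h_F(A')-h_F(A)=\tfrac12\log\deg\varphi-\log\ell\cdot\mathbb E_\sigma\, d(G_\sigma),\tag{1}$$
where $G_\sigma$ is the kernel of $\sigma\varphi$ on the semi-abelian models over $\mathcal O$.

**(B) Modular invariants** [Fa, §3; FC, Ch. V]. For every sufficiently divisible $w$, there are Siegel modular forms $F_0,\dots,F_a$ of genus $g$ and weight $w$ with the following properties.

* The map $j_g=(F_0:\dots:F_a)$ embeds the Satake compactification over $\overline{\mathbb Q}$ in $\mathbb P^a$.
* If $G$ is a semi-abelian scheme over a discrete valuation ring containing $\overline{\mathbb Q}$, with principally polarized abelian generic fibre, then the $F_i(G)$ generate $(\det\omega_G)^w$.
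* For all principally polarized $B$ of dimension $g$ over $\overline{\mathbb Q}$,
$$|h(j_g(B))-w\,h_F(B)|\le C\log\bigl(2+h(j_g(B))\bigr),\tag{2}$$
where $C$ depends only on the forms.

**(C) Arithmetic intersections** [Zh, §1]. On an irreducible projective variety $Y$ of dimension $n$, consider tensor products of pullbacks of $\mathcal O(1)$ from projective spaces, with the metrics defining $h$. Their normalized intersection numbers are symmetric and multilinear, and on points they give heights.

If a section $s$ of $L_0$ has norm at most $1$ everywhere and vanishes on no component of an effective $e$-cycle $Z$, then
$$(\bar L_0\cdots\bar L_e\mid Z)\ge(\bar L_1\cdots\bar L_e\mid Z\cdot\operatorname{div}s).\tag{3}$$
Using coordinate sections, one sees that all these numbers are nonnegative.

If $L$ is ample and $h_{\bar L}\le c$ on a Zariski dense set, Zhang's inequality [Zh, Thm. 1.10] gives
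$$\bar L^{n+1}\le(n+1)\,c\,\deg_LY.\tag{4}$$

**(D) Hodge–Tate maps** [Ta, Far]. A finite flat commutative group scheme $G$ over $\mathcal O$ of order $\ell^m$, with Cartier dual $G^D$, satisfies $d(G)+d(G^D)=m$. There is a functorial homomorphism
$$G(\mathcal O)=\operatorname{Hom}(G^D,\mathbb G_m)\to\omega_{G^D},\qquad x\mapsto x^*(dz/z).$$
Let $B$ have dimension $g$ and good reduction over a finite extension of $\mathbb Q_\ell$. The maps for the groups $B[\ell^k]$ give a linear map of rank $g$,
$$\alpha:T_\ell B\otimes\mathcal O\to\omega_{B^\vee}\simeq\mathcal O^g.$$
Its kernel over $\mathbb C_\ell$ is the weight $1$ summand of the Hodge–Tate decomposition $T_\ell B\otimes\mathbb C_\ell\simeq\mathbb C_\ell(1)^g\oplus\mathbb C_\ell^g$.

**(E) Monodromy** [De1, §4; An]. Consider a polarized abelian scheme over a smooth connected complex variety. At every base point, the identity component of the algebraic monodromy group is semisimple and is normalized by the Mumford–Tate group of the fibre. An endomorphism of a fibre that commutes with monodromy extends to the abelian scheme.

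**(F) Hodge classes** [De2, Bl]. Let $B$ be an abelian variety over $\overline{\mathbb Q}$, and let $\xi$ be a rational class of type $(0,0)$ in a tensor construction on $H_1(B(\mathbb C),\mathbb Q)$. Its de Rham component is defined over $\overline{\mathbb Q}$, and its $\ell$-adic component is fixed by an open Galois subgroup. For every $\sigma$, the de Rham comparison isomorphism for $\sigma B$ matches these two components.

## 3. From a dense set of points to one fibre

Put $o=(1:0:\dots:0)\in\mathbb P^n$.

**Lemma 5.** Let $Y$ be an irreducible projective variety of dimension $n\ge 1$ over $\overline{\mathbb Q}$. Let $\pi:Y\to\mathbb P^n$ be finite of degree $D$, and let $\rho:Y\to\mathbb P^b$ be a morphism with $\rho^*\mathcal O(1)\simeq\pi^*\mathcal O(r)$, where $r\geq1$. If $h(\pi y)+h(\rho y)\le c$ on a Zariski dense set, then
$$\sum_{y\in\pi^{-1}(o)}h(\rho y)\le(r+1)^nDc.$$

*Proof.* Let $\bar L$ and $\bar M$ be the metrized pullbacks of $\mathcal O(1)$ by $\pi$ and $\rho$. Nonnegativity and (4) give
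$$(n+1)\,\bar L^n\bar M\le(\bar L+\bar M)^{n+1}\le(n+1)(r+1)^nDc.$$
Since $\pi$ is finite, the divisors of $\pi^*x_1,\dots,\pi^*x_n$ meet properly, in an effective zero-cycle with support $\pi^{-1}(o)$. Applying (3) $n$ times shows that the sum is at most $\bar L^n\bar M$. ∎

**Proposition 6.** Let $\mathcal B\to S$ be as in Theorem 4, with $n=\dim S\ge1$. Fix $s_0\in S(\overline{\mathbb Q})$ and $c\in\mathbb R$. There is a constant $c^*$ with the following property.

Let $U\to S$ be any connected finite étale cover, and let $\mathcal Q\to U$ be any abelian scheme isogenous to $\mathcal B_U^2$. Suppose that the points $y$ with $h_F(B_y)\le c$ and $h_F(Q_y)\le2c$ are Zariski dense in $U$. Then
$$\frac1{\deg(U/S)}\sum_{y\in U_{s_0}}h_F(Q_y)\le c^*.$$

*Proof.* Choose forms $F_i$ of genus $g$ and $F'_i$ of genus $16g$ as in (B), of the same weight $w$. Let $X\subset\mathbb P^a$ be the closure of the image of $S$ under $j_g$. Choose a finite linear projection $X\to\mathbb P^n$ sending the image of $s_0$ to $o$. Let $D_0$ be the degree of $S\to\mathbb P^n$. These choices do not depend on $U$ or $\mathcal Q$.

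Let $Y$ be the normalization of $X$ in the function field of $U$. By Zariski's main theorem, $U$ is open in $Y$. The map $\pi:Y\to\mathbb P^n$ is finite of degree $D_0\deg(U/S)$. The bundle $L=\pi^*\mathcal O(1)$ is generated by the $F_i$ and restricts to $(\det\omega_{\mathcal B})^w$ on $U$.

Put $\mathcal Q'=(\mathcal Q\times\mathcal Q^\vee)^4$. Its generic fibre has a principal polarization, which extends over the normal base $U$. Choose an isogeny $q:\mathcal B_U^{16}\to\mathcal Q'$. The sections $q^*F'_i(\mathcal Q')$ of $L^{16}|_U$ define the map $\rho(y)=j_{16g}(Q'_y)$.

We claim that these sections extend to $Y$ and generate $L^{16}$. Let $R\supset\overline{\mathbb Q}$ be a discrete valuation ring, with a map $\operatorname{Spec}R\to Y$ sending the generic point into $U$. After a finite extension, both abelian varieties have semi-abelian models over $R$. The isogeny extends, and it induces an isomorphism on invariant differentials because its degree is invertible in $R$. By (B), our sections generate the same $R$-module as the monomials of degree $16$ in the $F_i$. That module is the pullback of $L^{16}$.

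Applying this to the local rings of prime divisors shows that the sections extend to the normal variety $Y$. Applying it to a curve through any given closed point, meeting $U$, shows that they have no common zero. Thus $\rho$ extends to $Y$, and $\rho^*\mathcal O(1)\simeq L^{16}$.

On the given dense set we have $h_F(Q'_y)=8h_F(Q_y)\le16c$. By (2), $h(\pi y)+h(\rho y)\le c'$ there, with $c'$ independent of $U$ and $\mathcal Q$. Lemma 5 gives
$$\frac1{\deg(U/S)}\sum_{y\in U_{s_0}}h(\rho y)\le17^nD_0c'.$$
Finally, (2) gives $h_F(Q_y)\le C'(1+h(\rho y))$, with $C'$ depending only on the forms. ∎

## 4. Height growth in one fibre

Let $B$ be an abelian variety of dimension $g$ over a number field $K$, with good reduction at all places above $\ell$. Put $T=T_\ell B$ and $V=T\otimes\mathbb Q_\ell$.

Each $\sigma$ identifies $T$ with $T_\ell(\sigma B)$. So (D) gives a map $\alpha_\sigma:T\otimes\mathcal O\to\mathcal O^g$, with kernel $W_\sigma$ over $\mathbb C_\ell$. We choose the basis of the target to depend only on $\sigma|_K$. For $\tau\in\operatorname{Gal}(\overline{\mathbb Q}/K)$, acting linearly through $T$, we then have
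$$\alpha_{\sigma\tau}=\alpha_\sigma\circ\tau,\qquad W_{\sigma\tau}=\tau^{-1}W_\sigma.\tag{5}$$
For $\theta\in\operatorname{End}T$, put
$$Q_k(\theta)=B^2/\{(x,\theta x):x\in B[\ell^k]\}.$$

**Lemma 7.** Suppose that $\theta W_{\sigma_0}\not\subset W_{\sigma_0}$ for some $\sigma_0$. There are an integer $t\ge1$ and constants $\varepsilon>0$ and $c_1$ such that
$$h_F(Q_k(\theta'))\ge\varepsilon k-c_1$$
for all $k\ge1$ and all $\theta'\equiv\theta\pmod{\ell^t}$.

*Proof.* Let $G_\sigma$ be the closure of the graph of $\theta'$ on $B[\ell^k]$ in the abelian scheme extending $\sigma B^2$. It is finite flat of order $\ell^{2gk}$. By (1) and (D),
$$h_F(Q_k(\theta'))-2h_F(B)=\log\ell\cdot\mathbb E_\sigma\bigl(d(G_\sigma^D)-gk\bigr).\tag{6}$$

Consider the linear map
$$\beta_{\sigma,\theta'}=(\alpha_\sigma,\alpha_\sigma\theta'):T\otimes\mathcal O\to\mathcal O^{2g}.$$
By functoriality for the inclusion $G_\sigma\subset\sigma B^2[\ell^k]$, its reduction modulo $\ell^k$ factors through $\omega_{G_\sigma^D}$.

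Let $a_1\le\dots\le a_{2g}\le\infty$ be the valuations of its elementary divisors. Its image modulo $\ell^k$ has length $\sum_i\max(0,k-a_i)$. Every $r\times r$ minor $\delta$ satisfies $v(\delta)\ge a_1+\dots+a_r$. Hence
$$d(G_\sigma^D)\ge rk-v(\delta).\tag{7}$$

Each $\alpha_\sigma$ has rank $g$. By (5), the least valuation of its $g\times g$ minors depends only on $\sigma|_K$. So there is $c_0\ge0$ such that $d(G_\sigma^D)\ge gk-c_0$ for all $\sigma$, $k$ and $\theta'$.

The kernel of $\beta_{\sigma_0,\theta}$ over $\mathbb C_\ell$ is a proper subspace of $W_{\sigma_0}$. This map therefore has a nonzero minor $\delta$ of size $g+1$. Choose an integer $t>v(\delta)$, and put $K_t=K(B[\ell^t])$.

If $\sigma$ agrees with $\sigma_0$ on $K_t$ and $\theta'\equiv\theta\pmod{\ell^t}$, then (5) gives $\beta_{\sigma,\theta'}\equiv\beta_{\sigma_0,\theta}\pmod{\ell^t}$. The corresponding minor still has valuation less than $t$. So (7) gives $d(G_\sigma^D)\ge(g+1)k-t$ for these $\sigma$. Substituting in (6),
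$$h_F(Q_k(\theta'))\ge2h_F(B)+\Bigl(\frac{k-t}{[K_t:\mathbb Q]}-c_0\Bigr)\log\ell.\qquad∎$$

## 5. Monodromy and the Hodge–Tate subspaces

Let $\mathcal B\to S$ be as in Theorem 4, and fix $s_0\in S(\overline{\mathbb Q})$. Put $B=B_{s_0}$ and $\Lambda=H_1(B(\mathbb C),\mathbb Z)$. Let $\Gamma\subset\operatorname{GL}(\Lambda)$ be the monodromy group, and assume that its Zariski closure $H$ is connected.

Choose a number field $K$ over which $S$, $\mathcal B$ and $s_0$ are defined. Choose a prime $\ell$ above which $B$ has good reduction. We use the notation of §4, with $T=\Lambda\otimes\mathbb Z_\ell$.

**Proposition 8.** Let $\theta\in\operatorname{End}V$. If $\gamma\theta\gamma^{-1}$ preserves $W_\sigma$ for all $\gamma\in\Gamma$ and all $\sigma$, then $\theta$ commutes with $\Gamma$.

*Proof.* Let $P\subset\operatorname{End}V$ be the $\mathbb Q_\ell$-subspace of all such $\theta$. It is stable under $\Gamma$, hence under $H$ and its Lie algebra $\mathfrak h$.

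The group $\operatorname{Gal}(\overline{\mathbb Q}/K)$ normalizes the $\ell$-adic closure of $\Gamma$, since the geometric fundamental group is normal in the arithmetic one. It also permutes the $W_\sigma$, by (5). So $P$ is a Galois subrepresentation of $\operatorname{End}V$.

*Step 1: all Hodge–Tate weights of $P$ are zero, at every $\sigma$.*

The stabilizer of $W_\sigma$ in $\operatorname{End}V\otimes\mathbb C_\ell$ is the sum of the parts of weights $0$ and $1$. Thus the weights of $P$ are nonnegative. Let $m$ be their sum, with multiplicity, over all embeddings $K\to\overline{\mathbb Q}_\ell$.

We use Faltings's determinant argument. The character $\det\operatorname{Ind}_K^{\mathbb Q}P$ is Hodge–Tate of weight $m$. By Tate's theorem on characters and class field theory for $\mathbb Q$, it is the $m$-th power of the cyclotomic character times a character of finite order.

By Weil's theorem, at almost all primes the Frobenius eigenvalues on $\operatorname{End}V$ have complex absolute value $1$. The same then holds on $\operatorname{Ind}_K^{\mathbb Q}P$. Hence $m=0$, and every weight is zero.

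*Step 2: every simple ideal of $\mathfrak h\otimes\mathbb Q_\ell$ has a nonzero Hodge–Tate weight at some $\sigma$.*

By (E), $\mathfrak h$ is semisimple. Let $\mathfrak a$ be a $\mathbb Q$-simple ideal, and let $E=\operatorname{End}_{\mathfrak a}(\mathfrak a)$. Then $E$ is a number field over which $\mathfrak a$ is absolutely simple. The simple ideals of $\mathfrak a\otimes\mathbb Q_\ell$ are $\mathfrak a_\lambda=\mathfrak a\otimes_EE_\lambda$, for the places $\lambda\mid\ell$ of $E$.

The Mumford–Tate group of $B$ is connected and normalizes $\mathfrak h$. It therefore preserves $\mathfrak a$ and acts trivially on the field $E$. So $\mathfrak a$ is a sub-Hodge structure of $\operatorname{End}\Lambda_{\mathbb Q}$, and $E$ acts on it by Hodge endomorphisms.

This Hodge structure is not purely of type $(0,0)$. If it were, the $\Gamma$-invariant Rosati form $\operatorname{tr}(xy^\dagger)$ would be positive definite on $\mathfrak a$. Since $\Gamma$ also preserves a lattice, it would act on $\mathfrak a$ through a finite group. The connected group $H$ would then act trivially, contradicting $[\mathfrak a,\mathfrak a]\ne0$.

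Extend the elements of $E$ by zero on a Hodge complement of $\mathfrak a$, and apply (F) to them. After enlarging $K$, each $\mathfrak a_\lambda$ is Galois stable. Also, $\mathfrak a$ has a filtered de Rham realization $\mathfrak a_{\rm dR}$ over $\overline{\mathbb Q}$, with an action of $E$.

Since $\operatorname{gr}^1\mathfrak a_{\rm dR}\ne0$, some embedding $\iota:E\to\overline{\mathbb Q}$ occurs in the action of $E$ on this space. Given $\lambda$, choose $\sigma$ such that $\sigma\iota$ induces $\lambda$. By (F), the comparison isomorphism at $\sigma$ is $E\otimes\mathbb Q_\ell$-linear. The de Rham module of $\mathfrak a_\lambda$ at $\sigma$ therefore has nonzero $\operatorname{gr}^1$. This proves Step 2.

*Conclusion.* If some $\mathfrak a_\lambda$ acted nontrivially on $P$, simplicity would give a Galois-equivariant injection $\mathfrak a_\lambda\to\operatorname{End}P$. Steps 1 and 2 make this impossible. So $\mathfrak h$ acts trivially on $P$, and hence so does $H$. ∎

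## 6. Proof of Theorem 4

We may assume $\dim S\ge1$. After passing to a connected finite étale cover, we may assume that $H$ is connected. We keep the notation of §5.

Suppose that the jumping points with $h_F\le c$ are dense. There are only countably many proper closed subvarieties of $S$ over $\overline{\mathbb Q}$. We can therefore choose a sequence $(s_i)_{i\ge1}$ of such points in which every infinite subsequence is dense.

*Step 1: a limiting endomorphism.* Write
$$\operatorname{End}\Lambda_{\mathbb Q}=(\operatorname{End}\Lambda_{\mathbb Q})^H\oplus J,$$
where $J$ is the sum of the nontrivial irreducible $H$-submodules. Parallel transport gives such a decomposition at every point of $S(\mathbb C)$. By (E), it is a decomposition of rational Hodge structures at every point.

Again by (E), $B_{s_i}$ has an endomorphism that does not commute with monodromy. Its $J$-component is a nonzero rational Hodge class. Rescale this component to be integral and primitive. It is then an endomorphism $f_i$ of $B_{s_i}$.

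Transport $f_i$ along a path to $s_0$. This gives a primitive element $\theta_i$ of $\operatorname{End}\Lambda$ lying in $J$. After passing to a subsequence, the $\theta_i$ converge in the compact set $\operatorname{End}T$ to an element $\theta\in J\otimes\mathbb Q_\ell$. Primitivity gives $\theta\ne0$, so $\theta$ does not commute with $\Gamma$.

*Step 2: an upper bound.* Let $U_k$ be the connected component of the finite étale $S$-scheme $\underline{\operatorname{End}}(\mathcal B[\ell^k])$ containing $(s_0,\theta\bmod\ell^k)$. Its fibre over $s_0$ is the $\Gamma$-conjugacy orbit $\Omega_k$ of $\theta\bmod\ell^k$. Let $\mathcal Q_k\to U_k$ be the quotient of $\mathcal B^2$ by the graph of the universal endomorphism.

For all large $i$, the point $y_i=(s_i,f_i\bmod\ell^k)$ lies in $U_k$. These points are dense, because $U_k$ is irreducible and finite over $S$. The isogeny
$$B_{s_i}^2\to B_{s_i}^2,\qquad(x,z)\mapsto(\ell^kx,\;z-f_i(x)),$$
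has as its kernel the graph of $f_i$ on $B_{s_i}[\ell^k]$. So the fibre of $\mathcal Q_k$ at $y_i$ is isomorphic to $B_{s_i}^2$, and its height is at most $2c$. Proposition 6 gives
$$\frac1{\#\Omega_k}\sum_{\theta'\in\Omega_k}h_F(Q_k(\theta'))\le c^*\qquad\text{for all }k.\tag{8}$$

*Step 3: a lower bound.* By Proposition 8, some $\Gamma$-conjugate $\theta^*$ of $\theta$ fails to preserve some $W_\sigma$. Apply Lemma 7 to $\theta^*$, obtaining $t$, $\varepsilon$ and $c_1$.

For $k\ge t$, the fibres of the map of orbits $\Omega_k\to\Omega_t$ all have the same size. So a fixed proportion $1/\#\Omega_t$ of the terms in (8) are at least $\varepsilon k-c_1$. The other terms are bounded below independently of $k$, by (A). The left side of (8) therefore tends to infinity, a contradiction. ∎

## 7. Proofs of Theorem 1 and Corollary 2

**Theorem 1(1) for principally polarized varieties.** Suppose that infinitely many types occur. In the fine moduli scheme with full level $3$ structure, choose points $z_i$ with $h_F\le c$ and pairwise distinct types.

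Let $Z$ be a minimal closed subset containing infinitely many $z_i$. It is irreducible of positive dimension, and each proper closed subset contains only finitely many $z_i$. Choose a connected finite étale cover $S$ of its smooth locus with connected algebraic monodromy. Lift the $z_i$ lying in that locus to $S$. Every infinite set of these lifts is dense.

Every endomorphism of the geometric generic fibre commutes with a finite-index subgroup of the monodromy group. By connectedness it commutes with the whole group, so it extends over $S$. Parallel transport now shows that all non-jumping fibres have the same type. Thus all but at most one of our lifts are jumping points. This contradicts Theorem 4.

**Theorem 1 in general.** For $A,A'\in\mathcal A(g,c)$, the variety
$$X=(A\times A'\times A^\vee\times A'^\vee)^4$$
is principally polarizable and lies in $\mathcal A(16g,16c)$. So its type $(\Lambda,R)$ belongs to a finite list. Fix one type in this list.

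The ring $R$ is an order in a semisimple $\mathbb Q$-algebra. By the Jordan–Zassenhaus theorem, there are idempotents $e_1,\dots,e_m\in R$ such that, for every idempotent $e\in R$, the right module $eR$ is isomorphic to some $e_iR$. Such an isomorphism gives $x\in eRe_i$ and $y\in e_iRe$ with $xy=e$ and $yx=e_i$. Hence $eX\simeq e_iX$.

Since $A$ and $A'$ are direct factors of $X$, we have $A\simeq e_iX$ and $A'\simeq e_jX$ for some $i,j$. The type of $A$ is $(e_i\Lambda,e_iRe_i)$. This proves part 1.

The isogenies $e_iX\to e_jX$ are exactly the elements of $e_jRe_i$ that map $e_i\Lambda$ injectively to $e_j\Lambda$ with finite cokernel. The degree is the order of that cokernel. So the minimal degree, when an isogeny exists, depends only on $(\Lambda,R,e_i,e_j)$. There are finitely many such data. This proves part 2. ∎

**Corollary 2.** By Theorem 1(2), every member of $\mathcal A(g,c)$ isogenous to $A$ is a quotient of $A$ by a subgroup of order at most $\kappa(g,\max\{c,h_F(A)\})$. There are finitely many such subgroups.

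For the second assertion, it suffices by Theorem 1(1) to consider CM varieties of one type $(\Lambda,R)$. Fix a commutative semisimple subalgebra $E\subset R\otimes\mathbb Q$ of dimension $2g$. Then $\Lambda_{\mathbb Q}$ is free of rank one over $E$. The complex structure on $\Lambda_{\mathbb R}$ commutes with $E$, so it is a square root of $-1$ in $E\otimes\mathbb R$. There are finitely many such elements. This gives finitely many isomorphism classes over $\mathbb C$, and hence over $\overline{\mathbb Q}$. ∎

## 8. Proof of Corollary 3

Put $g=\dim A$ and $T=T_pA$. Let $G\subset\operatorname{GL}(T)$ be the Galois image, and let $I$ be the closed normal subgroup generated by the inertia groups above $p$. We must show that $I$ is open in $G$.

Enlarging $K$ replaces $G$ by an open subgroup and can only shrink $I$. So we may assume that $A$ is semistable, that all its endomorphisms are defined over $K$, and that $G\subset1+p^2\operatorname{End}T$.

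*Step 1: if $u\in\operatorname{End}T$ commutes with $I$, then it commutes with $G$.*

Let $D\subset T^2$ be the graph of $u$. Let $A_m$ be the quotient of $A^2$ by the image of $D$ in $A^2[p^m]$.

Fix a place of $\overline{\mathbb Q}$ above $p$, and work over the completed maximal unramified extension of the corresponding completion of $K$. Let $X$ be the connected $p$-divisible group of the semi-abelian model of $A$. It has dimension $g$. By [SGA, Exp. IX], $T/T_pX$ is an extension of free $\mathbb Z_p$-modules with trivial inertia action.

There are no nonzero maps from a connected $p$-divisible group to an étale one. Tate's full faithfulness theorem [Ta] therefore shows that $u$ preserves $T_pX$, and then that it induces an endomorphism of $X$.

The graph of this endomorphism on $X[p^m]$ is a closed subgroup of the kernel of $A^2\to A_m$ on semi-abelian models. That kernel thus has $d\ge d(X[p^m])=gm$. This holds at every place above $p$, so (1) gives $h_F(A_m)\le2h_F(A)$. By Corollary 2, infinitely many $A_m$ are isomorphic over $\overline{\mathbb Q}$ to a single $A_{m_0}$.

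We now use Tate's limit argument. Identify $T_pA_m$ with the lattice $D_m=D+p^mT^2$. For infinitely many $m\ge m_0$, the isomorphisms give elements $f_m\in\operatorname{End}(A^2)\otimes\mathbb Q$ with
$$f_mD_{m_0}=D_m\subset D_{m_0}.$$
By compactness, a subsequence converges to some $f\in\operatorname{End}(A^2)\otimes\mathbb Q_p$ with $fD_{m_0}=\bigcap_mD_m=D$. Since $f$ commutes with $G$, the graph $D\otimes\mathbb Q_p$ is $G$-stable. So $u$ commutes with $G$.

*Step 2: $I$ is open.*

By Faltings's semisimplicity theorem, $\mathfrak g=\operatorname{Lie}G$ is reductive. Write $\mathfrak g=\mathfrak i\oplus\mathfrak j$ as a sum of ideals, with $\mathfrak i=\operatorname{Lie}I$. The elements of $\mathfrak j$ commute with $\mathfrak i$. They also commute with $I$, because each element of $I$ is the exponential of its logarithm. By Step 1 they commute with $G$. Hence $\mathfrak g/\mathfrak i$ is abelian.

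If this quotient were nonzero, an open subgroup of $G/I$ would surject onto $\mathbb Z_p$. This would give a $\mathbb Z_p$-extension of a number field that is unramified above $p$. Every $\mathbb Z_p$-extension is unramified away from $p$, so this contradicts the finiteness of the class number. Therefore $\mathfrak i=\mathfrak g$, and $I$ is open. ∎
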